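\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\Var}{\mathrm{Var}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assu}{Assumption}
\newtheorem{ex}{Example}

\title{Relaxation from a ground state for low-temperature Potts and gauge dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At low temperature, the Glauber dynamics of the Potts model on a torus mixes exponentially slowly. It is nevertheless expected to reach equilibrium within a phase quickly when started from a monochromatic configuration. With three colours or more the dynamics is not monotone, and this has remained open even in the plane. We prove it for every number of colours and every dimension $d\geqslant2$, at all sufficiently low temperatures: on $N$ sites, $N^{1+o(1)}$ single-site updates suffice. This validates a sampling algorithm proposed by Helmuth, Perkins and Regts. The proof also covers the four-dimensional toric code, where single-qubit thermal dynamics started from a code state keeps the logical information and thermalizes within its logical sector in time $N^{o(1)}$. This answers two questions of Bergamaschi, Gheissari and Liu.
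\end{abstract}

\section{Overview}

Consider the $q$-state Potts model on the torus $(\Z/L\Z)^d$, with $d\geqslant2$ and $N=L^d$ vertices. It is the probability measure on colourings $\sigma$ with values in $\Z_q=\Z/q\Z$ given by
\begin{equation}\label{eq:Gibbs}
\varrho(\sigma)\propto e^{-\beta|\nabla\sigma|}\,,
\end{equation}
where $|\nabla\sigma|$ counts the bichromatic edges. In the Glauber dynamics, each spin is resampled at rate one from its conditional law given the others. For large $\beta$, the measure $\varrho$ splits into $q$ phases, and going from one to another takes a time exponential in $L^{d-1}$ \cite{BCT}. Helmuth, Perkins and Regts \cite{HPR} proposed to avoid this bottleneck by starting from a monochromatic configuration of random colour, and asked whether polynomially many steps then produce a sample.

\paragraph{Monotone models.} For $q=2$, Gheissari and Sinclair \cite{GS} proved that, at every subcritical temperature, $N^{1+o(1)}$ steps suffice if $d=2$ and quasi-polynomially many if $d\geqslant3$. They reduce the question to the mixing time of a small box with plus boundary conditions, recently shown to be polynomial in the plane \cite{GG}. Biased random initial conditions on $\Z^2$ are treated in \cite{GSly}. For this model, the process started from the plus configuration stays above a stationary one, so it cannot leave its phase sooner.

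\paragraph{Metastability without monotonicity.} No such comparison exists for $q\geqslant3$. A stationary process remains in its phase for a long time, but a ground state has probability exponentially small in the volume, so this gives no information on the process started there. Even a subexponential bound for the Potts model is listed as an open problem in \cite{GS}. Results are available on expanders for a dynamics forbidden to create large droplets \cite{CGGPSV}, and on random regular graphs for the true dynamics \cite{GSS,LiSly}.

On lattices, the closest work is by Bergamaschi, Gheissari and Liu \cite{BGL}. For a class of models containing the Potts model and the four-dimensional toric code, they prove fast convergence from a ground state for a specially designed dynamics that updates blocks of polylogarithmic size. They leave open the case of single-site updates, noting that it is unknown for the planar Potts model. They also leave open whether the toric code, started from a code state, keeps its logical information at all. The thermal stability theorem of \cite{AHHH}, revisited in \cite{DOA}, starts from thermal equilibrium.

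\paragraph{Our approach: a modified process.} We borrow the strategy used by Monmarch\'e \cite{M} for mean-field diffusions. There, the process is changed outside a metastable domain so that it satisfies a functional inequality uniformly in the size of the system, and the consequences are transferred to the original process, which coincides with it until the exit time. The inequality is proven by conditioning on a collective variable, which is then controlled through a radial contraction.

Here the domain consists of the configurations with few large contours, and we modify the jumps rather than the energy. The collective variable is the family of large contours. The radial contraction becomes the deletion of randomly chosen layers of the lattice, a discrete form of Derrick's scaling argument \cite{D}.

A second ingredient replaces monotonicity. We interpolate between the ground state and equilibrium by erasing contours, and differentiate as in Russo's formula \cite{R}. Few initial contours have a lasting effect, and it follows that events which are rare at equilibrium are also rare for the process started from the ground state.

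\paragraph{Main contributions and organization.} For $\beta$ large, we prove that:
\begin{enumerate}
\item on the torus, the process started from a ground state reaches the corresponding phase in time $N^{o(1)}$ and remains there until time $e^{\sqrt L}$ (Theorem~\ref{thm:torus} and Corollary~\ref{cor:Potts});
\item on $\Z^d$, it converges faster than any power of time (Theorem~\ref{thm:Zd}).
\end{enumerate}
Section~\ref{sec:main} states these results and derives them from two propositions. Section~\ref{sec:gap} bounds the spectral gap of the modified process, using the shrinking of contours carried out in Section~\ref{sec:shrink}. The two propositions are proven in Sections~\ref{sec:conseq} and~\ref{sec:Harnack}. Standard estimates are in the Appendix.

\subsection*{General Notations}

A $j$-cell is a pair $(x,I)$, with $x$ a lattice point and $I\subset\{1,\dots,d\}$ of cardinality $j$. We regard it as located at $x$. Distances are taken in the supremum norm, and $B(x,r)$ is the ball of radius $r$. A $j$-cochain is a map from $j$-cells to $\Z_q$. We write $|\eta|$ for the size of the support of $\eta$, and often identify $\eta$ with this support. The coboundary is
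\[
\nabla\sigma(x,J)=\sum_{i\in J}\epsilon(i,J)\big[\sigma(x+\be_i,J\setminus i)-\sigma(x,J\setminus i)\big],\qquad \epsilon(i,J)=(-1)^{|\{j\in J,\ j<i\}|},
\]
and $\eta$ is closed if $\nabla\eta=0$. Constants $C$ may change from line to line. They depend only on $d$ and $q$, and never on $\beta$.

\section{Main results}\label{sec:main}

\subsection{Settings}

Spins are carried by the $k$-cells, called \emph{sites}. The $(k+1)$-cells are called \emph{checks}. A configuration is a $k$-cochain $\sigma$, its \emph{syndrome} is $\nabla\sigma$, and $\varrho$ is given by \eqref{eq:Gibbs}. The following is in force throughout.

\begin{assu}\label{assu}
We have $d,q\geqslant2$, and either $k=0$, or $q=2$ and $k=d-2$.
\end{assu}

Each site $c$ has a Poisson clock with independent uniform marks. When it rings, $\sigma$ becomes $\sigma+a\1_c$, where $a\in\Z_q$ is drawn with probability proportional to $e^{-\beta|\nabla\sigma+a\nabla\1_c|}$, as a function of the mark and of the syndrome on the checks containing $c$. The syndrome is thus itself a Markov process. We write $\Phi_t\eta$ for its value at time $t$ starting from $\eta$, with the same clocks and marks for all $\eta$. On the torus it is reversible for the law $\mu$ of $\nabla\sigma$ under $\varrho$. Let $[\sigma]$ be the class of $\sigma$ modulo coboundaries.

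\begin{ex}
For $k=0$ this is the Potts model, and $[\sigma]=\sigma$.
\end{ex}

\begin{ex}
For $q=2$, $d=3$, $k=1$ this is the Ising gauge theory. For $q=2$, $d=4$, $k=2$, it describes the bit-flip errors of the toric code, and $[\sigma]$ is the error modulo stabilizers. Starting from a code state, the Davies dynamics with single-qubit $X$ and $Z$ couplings and heat-bath rates consists of two independent copies of this process, one for each type of error \cite{AHHH}.
\end{ex}

Two checks are adjacent if their distance is at most one. A \emph{contour} is a non-zero closed $(k+1)$-cochain $\gamma$ with finite connected support. Its weight is $w(\gamma)=e^{-\beta|\gamma|}$, and its root is the location of its first check in lexicographic order. The connected components of a closed cochain $\eta$ are closed. We write $\gamma\in\eta$ if $\gamma$ is one of them, and $\gamma\sim\eta$ (\emph{compatible}) if the two supports are at distance at least two.

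The \emph{gas} on a finite set of contours is the law on its pairwise compatible subfamilies proportional to $\prod w(\gamma)$. We identify a family with its sum. For large $\beta$, the gas of all contours contained in $B(0,n)\subset\Z^d$ converges as $n\to\infty$ to a law $\pi$, which is invariant for the dynamics (Lemma~\ref{lem:gas}).

On a large torus, a contour with $|\gamma|\leqslant\sqrt L$ can be written $\gamma=\nabla\sigma_\gamma$ with $\sigma_\gamma$ supported within distance $C|\gamma|$ of $\gamma$ (Lemma~\ref{lem:notrap}). The \emph{phase} of the ground state $0$ is
\[
\mathcal S=\Big\{[\sigma]:\ |\gamma|\leqslant\sqrt L\text{ for all }\gamma\in\nabla\sigma,\text{ and }[\sigma]=\Big[\sum_{\gamma\in\nabla\sigma}\sigma_\gamma\Big]\Big\},
\]
and $\varrho^0$ is the law of $[\sigma]$ under $\varrho$, conditioned on $\mathcal S$. For the Potts model, $\mathcal S$ consists of small droplets in a sea of colour $0$. For the toric code, it consists of the errors that are undone by correcting each contour locally.

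\subsection{Results}

Set $\kappa=1/(10(d+3))$. There exist $\beta_0,t_*$, depending only on $d$ and $q$, such that the three following statements hold for all $\beta\geqslant\beta_0$.

\begin{thm}\label{thm:torus}
Let $L\geqslant t_*^2$ and $\sigma_0=0$. For all $t\in[t_*,e^{\sqrt L}]$,
\[
\big\|\mathrm{Law}([\sigma_t])-\varrho^0\big\|_{TV}\leqslant L^{2d}\exp\Big(-\big(\ln (t\wedge\sqrt L)\big)^{1+\kappa}\Big).
\]
\end{thm}

\begin{cor}\label{cor:Potts}
Start the discrete-time Glauber dynamics of the Potts model from a monochromatic configuration of uniform colour. For every $A>0$ and $N$ large enough, its law after any number of steps larger than $N\exp((\ln N)^{1-\kappa/2})$ is within $N^{-A}$ of $\varrho$ in total variation.
\end{cor}

On $\Z^d$, for a deterministic set $\cA$ of contours, let $\eta^{\cA}$ be the sum of the contours of $\eta$ that belong to $\cA$. With $\eta$ of law $\pi$ and $u$ ranging over checks, set
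\[
\delta(t)=\sup_{\cA,u}\ \PP\big(\Phi_t\eta^{\cA}(u)\neq\Phi_t0(u)\big).
\]

\begin{thm}\label{thm:Zd}
For all $t\geqslant t_*$, $\delta(t)\leqslant\exp(-(\ln t)^{1+2\kappa})$.
\end{thm}

Let us spell out the scope of these statements.
\begin{itemize}
\item When $\cA$ contains all contours, Theorem~\ref{thm:Zd} couples the syndrome started from the ground state with a stationary one.
\item For the toric code, between times $\exp((\ln N)^{1-\kappa/2})$ and $e^{\sqrt L}$, the state is superpolynomially close to the Gibbs state of the initial logical sector. In particular, local decoding returns the initial code state. At earlier times, it can be recovered by letting the system evolve before decoding.
\item The temperature is fixed independently of $L$, but it has to be low. We do not reach the critical point, nor the stretched exponential rate that the droplet picture of \cite{HF} suggests.
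\end{itemize}

\subsection{Proofs of the main results}

From now on, all clocks are slowed by a constant factor, so that information travels at speed at most one (Lemma~\ref{lem:cone}). This is harmless for the statements above. Set
\[
\Delta(t)=\max_u\PP\big(\Phi_t\eta(u)\neq\Phi_t\eta'(u)\big),\qquad\eta,\eta'\text{ independent with law }\pi .
\]
Proposition~\ref{prop:Delta} shows that $\Delta(t)\leqslant\exp(-(\ln t)^{1+3\kappa})$ for $t$ larger than a constant.

\begin{proof}[Proof of Theorem~\ref{thm:Zd}]
Let $t_1$ be a large power of two. By Lemma~\ref{lem:cone} and \eqref{eq:Peierls}, $\delta(t)\leqslant e^{-t/2}+Ct^de^{-\beta/2}$. Hence the bound holds on $[t_1,2t_1]$ once $\beta$ is large in terms of $t_1$. It remains to show that, if it holds on $[t_1,t]$, then it holds at $2t$.

Fix $\cA$ and a check $u$ located at $x$. Let $\cA'$ contain all contours, except those outside $\cA$ which have size at most $t$ and are rooted in $B(x,3t)$. Then $\eta^{\cA}=\eta^{\cA'}$ on $B(x,2t)$ unless a contour of size larger than $t$ meets this box. So $\Phi_{2t}\eta^{\cA}(u)=\Phi_{2t}\eta^{\cA'}(u)$, except with probability $e^{-t/3}$.

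Let $Y$ be the value at $u$ and at time $2t$ of a process started at time $t$ from an independent sample $\eta'$ of $\pi$. We apply Proposition~\ref{prop:Harnack} to $\cA'$ and $f(\zeta)=\PP(\Phi_t\zeta(u)\neq\Phi_t\eta'(u))$, which gives
\[
\PP\big(\Phi_{2t}\eta^{\cA}(u)\neq Y\big)\leqslant e^{-t/3}+C\Delta(t)^{1/3}.
\]
This holds for $\cA=\emptyset$ too, with the same $Y$. Thus $\delta(2t)\leqslant2e^{-t/3}+C\Delta(t)^{1/3}$, which is at most $\exp(-(\ln 2t)^{1+2\kappa})$ if $t_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
We use twice the standard fact that, as $k<d$, a closed $k$-cochain supported in a box of radius $C\sqrt L$ is a coboundary (for $k=0$, it vanishes).

Let $s=t\wedge\sqrt L$, and draw $\eta$ from $\mu$ conditioned on having no contour larger than $\sqrt L$. Enumerate the vertices $x_1,\dots,x_N$. Let $\sigma^j$ be the sum of the $\sigma_\gamma$ over the $\gamma\in\eta$ rooted in $\{x_1,\dots,x_j\}$. Then $\sigma^0=0$ and $[\sigma^N]$ has law $\varrho^0$. Run the dynamics from all these configurations with the same marks.

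By Lemmas~\ref{lem:cone} and~\ref{lem:gas}(3), the syndromes of $\sigma^j_s$ and $\sigma^0_s$ differ at a given check with probability at most $\delta(s)+e^{-\sqrt L/3}$. Moreover $\sigma^j-\sigma^{j-1}$ is supported in $B(x_j,C\sqrt L)$. By Lemma~\ref{lem:cone}, the same holds at time $s$ with a larger $C$, except with probability $e^{-\sqrt L/2}$. Outside an event of probability $CL^{2d}(\delta(s)+e^{-\sqrt L/3})$, each $\sigma^j_s-\sigma^{j-1}_s$ is therefore closed and supported in such a box. In that case $[\sigma^0_s]=[\sigma^N_s]$, and this equality persists at all later times.

It remains to compare the law of $[\sigma^N_t]$ with $\varrho^0$. If all contours have size at most $\sqrt L$ before and after an update, this update changes $\sigma-\sum\sigma_\gamma$ by a closed cochain supported in a box of radius $C\sqrt L$. So $\mathcal S$ can only be left by creating a larger contour. Since the law of $\eta$ is at most $2\mu$, stationarity and Lemma~\ref{lem:gas}(3) show that this happens before time $t$ with probability at most $CtL^{2d}e^{-\beta\sqrt L/2}\leqslant e^{-\sqrt L}$. The process killed on leaving $\mathcal S$ has a law bounded by $\varrho^0$, by invariance of $\varrho$. Hence $[\sigma^N_t]$ is within $e^{-\sqrt L}$ of $\varrho^0$, and Theorem~\ref{thm:Zd} concludes.
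\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Potts}]
In the previous proof, take $s=\frac12\exp((\ln N)^{1-\kappa/2})$, so that $(\ln s)^{1+\kappa}/\ln N\to\infty$. With probability $1-e^{-N}$ there are at most $2Ns$ rings before time $s$. So the discrete-time chains started from $\sigma^0$ and $\sigma^N$ have merged after $2Ns$ steps, except with superpolynomially small probability. Add the same uniform element of $\Z_q$ to all spins of both chains. The second one then starts from $\varrho$ conditioned on having no contour larger than $\sqrt L$, so its law is within $e^{-\sqrt L}$ of $\varrho$ at all steps.
\end{proof}

\section{The modified process}\label{sec:gap}

In this section and the next one, $\ell$ is an integer larger than a suitable constant, $L\geqslant\ell^{10}$, and $m=\lceil\ell^{1/(d+2)}\rceil$. A contour is \emph{large} if its size exceeds $m$, and \emph{small} otherwise. We write $A\preccurlyeq A'$ if
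\[
A\leqslant\exp\big(C(\beta+\ln\ell)m^{d+1}\big)A'.
\]
Note that $\ell/m\leqslant m^{d+1}$. The metastable domain $\cD$ is the set of syndromes on the torus such that, for every $x$, the large contours meeting $B(x,30\ell^2)$ have total size at most $\ell$.

The modified process performs the Glauber updates and, in addition, jumps from $\eta$ to $\eta'$ at rate $\mu(\eta')$ whenever $\eta\notin\cD$ or $\eta'\notin\cD$. It is reversible for $\mu$, and it coincides with the Glauber dynamics until it leaves $\cD$.

\begin{thm}\label{thm:gap}
For $\beta$ larger than a constant, the inverse spectral gap of the modified process is at most
\[
T=\min\big(e^{C\ell},\,e^{\beta\ell^{1-10\kappa}}\big),
\]
uniformly in $L$. Started from $\mu$, this process visits $\cD^c$ before time $t\geqslant1$ with probability at most $CtL^{2d}e^{-\beta\ell/2}$.
\end{thm}

The point is that $\ln T$ is sublinear in $\ell$, while the logarithm of the exit time is at least linear. Write $\cE=\sum_c\cE_c$ for the Dirichlet form of the Glauber dynamics. The theorem rests on two lemmas, proven below.

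\begin{lem}\label{lem:compare}
For $n\leqslant\ell$,
\[
\sum_\eta\mu(\eta)\sum_{\gamma\in\eta,\ |\gamma|\leqslant n}\big(f(\eta)-f(\eta-\gamma)\big)^2\leqslant e^{Cn}\cE(f).
\]
Moreover, for $p=Cm^{d+1}$, summing over the closed $\theta$ supported in $B(x,30\ell^2)$ with $|\theta|\leqslant p$,
\[
H_x(f):=\sum_\theta\sum_\eta\mu(\eta)\big(f(\eta+\theta)-f(\eta)\big)^2\preccurlyeq\sum_{c\in B(x,40\ell^2)}\cE_c(f).
\]
\end{lem}

\begin{lem}\label{lem:large}
For every $x$, summing over the large contours $\gamma$ rooted at $x$,
\[
\sum_{\eta\in\cD}\mu(\eta)\sum_{\gamma\in\eta}\big(f(\eta)-f(\eta-\gamma)\big)^2\preccurlyeq H_x(f).
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
In $\Var_\mu f=\frac12\sum\mu(\eta)\mu(\eta')(f(\eta)-f(\eta'))^2$, the pairs outside $\cD^2$ give exactly the Dirichlet form of the additional jumps. The other pairs give $\mu(\cD)^2\Var_{\mu(\cdot|\cD)}f$.

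We apply Lemma~\ref{lem:birth} to $\cD$. A contour $\gamma$ can block $\gamma'$ only if they are incompatible, or if both are large and within distance $60\ell^2$. The sum of $w(\gamma')|\gamma'|$ over such $\gamma'$ is at most $Ce^{-\beta}|\gamma|+C\ell^{2d}(Ce^{-\beta})^m\leqslant|\gamma|/2$. Hence
\[
\mu(\cD)\Var_{\mu(\cdot|\cD)}f\leqslant2\sum_{\eta\in\cD}\mu(\eta)\sum_{\gamma\in\eta}\big(f(\eta)-f(\eta-\gamma)\big)^2.
\]
By Lemma~\ref{lem:compare} with $n=\ell$, this is at most $e^{C\ell}\cE(f)$. By the same lemma with $n=m$, together with Lemma~\ref{lem:large} summed over $x$, it is also $\preccurlyeq\cE(f)$. Since $\frac{d+1}{d+2}<1-10\kappa$, the bound on the gap follows.

By Lemma~\ref{lem:gas}(3), some contour is larger than $\ell$ with probability at most $CL^de^{-\beta\ell/2}$. Conditionally on the contrary, $\mu$ is a gas. The large contours meeting a given box $B(x,30\ell^2)$ then have total size above $\ell$ with probability at most $e^{-\beta\ell/2}\prod(1+w(\gamma)^{1/2})\leqslant Ce^{-\beta\ell/2}$, the product being over all large contours meeting the box. Thus $\mu(\cD^c)\leqslant CL^de^{-\beta\ell/2}$. At stationarity, the rate of entrances in $\cD^c$ equals the rate of exits, which is at most $CL^d\mu(\cD^c)$.
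\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Up to the clock rate, $\cE_c(f)$ is the mean conditional variance of $f$ on the classes $\eta+\Z_q\nabla\1_c$. Hence, for $a\in\Z_q$ and $\eta'=\eta+a\nabla\1_c$,
\begin{equation}\label{eq:flip}
\sum_\eta\min(\mu(\eta),\mu(\eta'))\big(f(\eta')-f(\eta)\big)^2\leqslant C\cE_c(f).
\end{equation}
For $\gamma\in\eta$, go from $\eta$ to $\eta-\gamma$ through the states $\eta-\gamma+\gamma_j$ given by Lemma~\ref{lem:notrap}. All of them have probability at least $\mu(\eta)$. We apply the Cauchy--Schwarz inequality along this path, and then \eqref{eq:flip} for each fixed $\gamma$ and $j$. A given site is used by at most $e^{Cn}$ pairs $(\gamma,j)$, which proves the first bound.

Likewise, remove the contours of $\theta$ one after the other. This yields a path of length at most $Cp^C$ from $\eta+\theta$ to $\eta$, whose states have probability at least $e^{-\beta p}\mu(\eta)$. There are at most $e^{Cp\ln\ell}$ choices for $\theta$, and the second bound follows.
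\end{proof}

For Lemma~\ref{lem:large}, we integrate out the small contours. A \emph{cluster} $\Gamma$ is a finite set of contours of $\Z^d$ whose union is connected. It \emph{touches} a check if it comes within distance one of it. By the Koteck\'y--Preiss theorem \cite{KP}, for large $\beta$ there are translation-invariant numbers $\phi(\Gamma)$ such that the gas on any finite set $\mathcal P$ has partition function $\exp\sum_{\Gamma\subset\mathcal P}\phi(\Gamma)$, and
\begin{equation}\label{eq:KP}
\sum_{\Gamma\text{ touching }u}|\phi(\Gamma)|\exp\Big(3\sum_{\gamma\in\Gamma}|\gamma|\Big)\leqslant1\qquad\text{for every check }u.
\end{equation}
For a finite set $S$ of checks, let $\Psi(S)$ be the sum of $\phi(\Gamma)$ over the clusters of small contours touching $S$. This function is translation invariant, and \eqref{eq:KP} gives
\begin{equation}\label{eq:Psi}
|\Psi(S)-\Psi(S')|\leqslant|S\triangle S'|,\qquad|\Psi(S\cup S')-\Psi(S)-\Psi(S')|\leqslant\sum_{u\in S}e^{-\mathrm{dist}(u,S')}.
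\end{equation}
The effective weight of a family $\xi$ of large contours is $W(\xi)=e^{-\beta|\xi|-\Psi(\xi)}$.

Fix a box $B(x,r)$ with $r\leqslant30\ell^2$. Let $\cX$ be the set of closed $\xi$ supported in $B(x,r+2\ell)$, with $|\xi|\leqslant2\ell$, all of whose contours are large. Let $\cX_0$ consist of those supported in $B(x,r)$ with $|\xi|\leqslant\ell$. The next inequality is proven in Section~\ref{sec:shrink}.

\begin{prop}\label{prop:flow}
With $p=Cm^{d+1}$, for all $F:\cX\to\mathbb R$,
\[
\sum_{\xi\in\cX_0}W(\xi)\big(F(\xi)-F(0)\big)^2\preccurlyeq\sum_{\xi,\xi'\in\cX,\ |\xi-\xi'|\leqslant p}\min(W(\xi),W(\xi'))\big(F(\xi)-F(\xi')\big)^2.
\]
\end{prop}

\begin{proof}[Proof of Lemma~\ref{lem:large}]
For $r=10\ell j$ with $1\leqslant j\leqslant\ell+1$, let $\cD_r$ be the set of $\eta\in\cD$ with no large contour meeting $B(x,r+10\ell)\setminus B(x,r)$. These sets cover $\cD$ by the pigeonhole principle, so we may fix $r$ and sum over $\cD_r$ only.

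Decompose $\eta\in\cD_r$ as $\omega+\xi+\chi$. Here $\omega$ gathers the contours not contained in $B=B(x,r+5\ell)$, while $\xi$ and $\chi$ gather respectively the large and the small contours contained in $B$. Then $\xi\in\cX_0$, and $\omega$ vanishes on $B(x,r+4\ell)$.

Fix such an $\omega$. For $\xi\in\cX$, let $\nu_\xi$ be the gas of small contours contained in $B$ and compatible with $\omega+\xi$. Let $F(\xi)$ and $V(\xi)$ be the mean and variance of $\chi\mapsto f(\omega+\xi+\chi)$ under $\nu_\xi$. Set $P(\xi)=\sum_\chi\mu(\omega+\xi+\chi)$, summing over the support of $\nu_\xi$. By the cluster expansion, $P(\xi)/P(0)$ is given by the same formula as $W(\xi)$, except that some clusters reaching distance $\ell$ from $\xi$ are missing. By \eqref{eq:KP} they contribute at most $2\ell e^{-\ell}\leqslant1$. So Proposition~\ref{prop:flow} holds with $P$ in place of $W$.

Lemma~\ref{lem:birth} applied to $\nu_\xi$ gives
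\begin{equation}\label{eq:bath}
\sum_\omega\sum_{\xi\in\cX}P(\xi)V(\xi)\leqslant2H_x(f).
\end{equation}
If $|\xi-\xi'|\leqslant p$, let $\nu$ be $\nu_\xi$ conditioned on compatibility with $\xi'$. By \eqref{eq:KP}, $\nu\leqslant e^p\nu_\xi$ and $\nu\leqslant e^p\nu_{\xi'}$. Comparing $F(\xi)$ and $F(\xi')$ with the corresponding means under $\nu$, we get
\[
\big(F(\xi)-F(\xi')\big)^2\leqslant3e^p\Big[V(\xi)+V(\xi')+\E_{\nu_\xi}\big(f(\omega+\xi+\chi)-f(\omega+\xi'+\chi)\big)^2\Big].
\]
Each $\xi$ has at most $e^{Cp\ln\ell}$ such neighbours $\xi'$. Proposition~\ref{prop:flow} and \eqref{eq:bath} therefore yield
\[
\sum_{\eta\in\cD_r}\mu(\eta)\big(f(\eta)-F(0)\big)^2\leqslant\sum_\omega\sum_{\xi\in\cX_0}P(\xi)\Big[V(\xi)+\big(F(\xi)-F(0)\big)^2\Big]\preccurlyeq H_x(f),
\]
where $F(0)$ depends on $\eta$ through $\omega$.

Finally, if $\gamma\in\eta$ is large and rooted at $x$, then $\eta-\gamma$ lies in $\cD_r$, has the same $\omega$, and satisfies $\mu(\eta)=w(\gamma)\mu(\eta-\gamma)$. At most one contour of $\eta$ is rooted at $x$, and the weights of all contours rooted at $x$ add up to at most one. The sum to be bounded is thus at most four times the left-hand side above.
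\end{proof}

\section{Shrinking the large contours}\label{sec:shrink}

We prove Proposition~\ref{prop:flow} by sending each $\xi$ to $0$ along a random path and bounding the congestion, as in \cite{S}. We work on $\Z^d$, and write $\xi_>$ for the sum of the large contours of a closed cochain $\xi$.

\subsection{Deleting a layer}

A \emph{layer} is a hyperplane $\{y_i=h\}$. Fix one, and let $\xi$ be closed. Define the $k$-cochain $\iota\xi(y,I)=\epsilon(i,I)\xi(y,I\cup i)$ if $i\notin I$, and $\iota\xi(y,I)=0$ otherwise. For $Q\subset\Z^d$, set
\[
\xi^Q=\xi+\nabla\big(\1_{\{y\in Q,\ y_i\geqslant h\}}\,\iota\xi\big).
\]
This cochain is closed and supported within distance one of $\xi$. Since $\nabla\iota+\iota\nabla$ is the forward difference in direction $i$, whenever $B(y,1)\subset Q$ we have
\begin{equation}\label{eq:delete}
\xi^Q(y,J)=\begin{cases}\xi(y+\be_i,J)&\text{if }y_i\geqslant h,\\ \xi(y,J)+\xi(y+\be_i,J)&\text{if }y_i=h-1\text{ and }i\in J,\\ \xi(y,J)&\text{otherwise.}\end{cases}
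\end{equation}
If $B(y,1)\cap Q=\emptyset$, then $\xi^Q(y,J)=\xi(y,J)$. In words, inside $Q$ the checks lying in the layer are erased, and those above it move down by one unit.

Let $D(y)$ be the distance from $y$ to $Q^c$ if $y\in Q$, and to $Q$ otherwise. Summing over the checks $(y,J)$ of $\xi$, define
\[
g_Q=\sum\1_{\{y\in Q,\ y_i=h,\ i\notin J\}},\qquad n_Q=\sum\1_{\{y\in Q\}}e^{-|y_i-h|},\qquad b_Q=\sum e^{-D(y)}.
\]
The first quantity is the gain in energy. The two others control the costs along the layer and along the boundary of $Q$. For $Q=\Z^d$ we have $b_Q=0$.

\begin{lem}\label{lem:preimage}
Fix the layer, $Q$, $\zeta$ and $g,b\geqslant0$. Let $\mathcal Y$ be the set of $\xi\in\cX$ such that $(\xi^Q)_>=\zeta$, $g_Q=g$, $n_Q\leqslant6dg$ and $b_Q\leqslant b$. Then $|\zeta|\leqslant|\xi|-g+Cb$ for $\xi\in\mathcal Y$, and
\[
\sum_{\xi\in\mathcal Y}W(\xi)\leqslant Ce^{-\beta g/2}e^{C(\beta+\ln\ell)b}\,W(\zeta).
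\]
If $Q=\Z^d$, $b=0$, $g\geqslant1$ and $\zeta$ has no check within distance $3$ of the layer, the right-hand side can be multiplied by $e^{-\beta m/C}$.
\end{lem}

\begin{proof}
Call a check located at $y$ \emph{marginal} if $D(y)\leqslant2$. Call it \emph{central} if it is not marginal, $y\in Q$ and $|y_i-h|\leqslant1$. The other checks are \emph{regular}. For a regular check $u$, let $\hat u=u-\be_i$ if $y\in Q$ and $y_i>h$, and $\hat u=u$ otherwise. This map is injective, sends adjacent checks to adjacent checks, and satisfies $\xi^Q(\hat u)=\xi(u)$. For $\xi\in\mathcal Y$, let $z=|\xi^Q|-|\zeta|$ be the total size of the small contours of $\xi^Q$.

\emph{Weights.} The cochain $\xi^Q$ has at most $Cb$ marginal checks. By \eqref{eq:delete}, its other checks come from distinct checks of $\xi$ that are not counted in $g_Q$. Hence $|\zeta|+z\leqslant|\xi|-g+Cb$.

All but $C(g+b)$ checks of $\xi$ are regular, and all but $C(g+b)$ checks of $\xi^Q$ are their images. Split the regular checks of $\xi$ into the set $S_1$ of those which move and the set $S_0$ of the others. A check of $S_1$ located at $y$ is at distance at least $\min(y_i-h,D(y))$ from $S_0$. By \eqref{eq:Psi} and translation invariance, both $\Psi(S_0\cup S_1)$ and $\Psi(S_0\cup(S_1-\be_i))$ are within $C(g+b)$ of $\Psi(S_0)+\Psi(S_1)$. So $|\Psi(\xi)-\Psi(\zeta)|\leqslant C(g+z+b)$, and
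\begin{equation}\label{eq:weight}
W(\xi)\leqslant e^{-(\beta-C)(g+z)+C\beta b}\,W(\zeta).
\end{equation}

\emph{Counting.} Fix $z$. The values of $\xi$ at the regular checks $u$ with $\zeta(\hat u)\neq0$ are determined by $\zeta$; call these checks \emph{known}. The marginal checks of $\xi$ and their values can be chosen in at most $e^{Cb\ln\ell}$ ways. The remaining part $R$ of $\xi$ consists of central checks, and of regular checks whose images lie in small contours of $\xi^Q$. Thus $|R|\leqslant Cg+z$.

A regular check of $R$ is not adjacent to a known check, since their images would belong to the same contour of $\xi^Q$. Call \emph{anchors} the marginal checks of $\xi$ and the known checks in $Q$ within distance $2$ of the layer. They are already determined, and there are at most $C(g+b)$ of them. Each connected component of $R$ either is adjacent to an anchor, or is an entire contour of $\xi$. In the second case its size exceeds $m$, and its root has at most $C\ell^{2d}\leqslant2^m$ possible positions. There are at most $C^n$ cochains with a connected support of size $n$ through a given check. Choosing first which neighbours of anchors serve as starting points, then the sizes of the components, and then the components, we find at most $C^{1+g+z+b}$ possibilities for $R$.

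Combining this count with \eqref{eq:weight} and summing over $z\geqslant0$ proves the bound. In the last situation of the statement there is no anchor and $R\neq0$. So $Cg+z>m$, which provides the additional factor.
\end{proof}

\subsection{The paths}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
Let $\xi\in\cX$ with $0<|\xi|\leqslant\ell$. For each layer, write $g$ and $n$ for $g_{\Z^d}$ and $n_{\Z^d}$. Summing over all layers,
\[
\sum g=(d-k-1)|\xi|\geqslant|\xi|,\qquad\sum n\leqslant3d|\xi|.
\]
Call a layer \emph{good} if $n\leqslant6dg$. The sum of $g$ over the good layers is then at least $|\xi|/2$. Let $K$ be the kernel that picks a good layer with probability proportional to $g$, hence at most $2g/|\xi|$, and moves to $(\xi^{\Z^d})_>$. This strictly decreases the size.

Fix $\zeta$ and apply Lemma~\ref{lem:preimage} with $Q=\Z^d$. At most $7d|\zeta|$ layers are within distance $3$ of $\zeta$, and this number is compensated by the factor $1/|\xi|$. At most $C\ell^2$ other layers can be used. Therefore, for large $\beta$,
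\begin{equation}\label{eq:excessive}
\sum_\xi W(\xi)K(\xi,\zeta)\leqslant C\big(1+\ell^2e^{-\beta m/C}\big)\sum_{g\geqslant1}ge^{-\beta g/2}\,W(\zeta)\leqslant\frac12W(\zeta).
\end{equation}
Started in $\cX_0$, the chain with kernel $K$ reaches $0$ in at most $\ell$ steps, so it stays in $\cX$. Give mass $W(\xi_0)$ to the chain started at each $\xi_0\in\cX_0$. Iterating \eqref{eq:excessive}, the total mass passing through any state $\xi$ is at most $2W(\xi)$.

We now cut each transition into small moves. Given $\xi$, by averaging over translations, we can choose a grid of cubes of side $m$ such that $b_Q\leqslant C\ell/m$ for every union $Q$ of cubes. Since the contours of $\xi$ are large, at most $C\ell/m$ cubes meet $\xi$. Given also a good layer, order these cubes $Q$ by decreasing ratio $g_Q/n_Q$, and let $Q_j$ be the union of the first $j$. This ordering ensures that $n_{Q_j}\leqslant6dg_{Q_j}$ for all $j$. The states $(\xi^{Q_j})_>$ lead from $\xi$ to $(\xi^{\Z^d})_>$. They have size at most $\ell+C\ell/m\leqslant2\ell$, so they belong to $\cX$.

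Two successive cochains $\xi^{Q_j}$ differ on at most $Cm^d$ checks. Their large parts can differ only on these checks and on the small contours adjacent to them, hence on at most $p=Cm^{d+1}$ checks.

The layer and the set $Q_j$ can be specified in at most $e^{C(\ell/m)\ln\ell}$ ways. Summing Lemma~\ref{lem:preimage} over these choices and over $g$, with $b=C\ell/m$, the total mass of visits of the refined paths to any $\zeta\in\cX$ is $\preccurlyeq W(\zeta)$. The mass carried by a move from $\zeta$ to $\zeta'$ is thus $\preccurlyeq\min(W(\zeta),W(\zeta'))$. The refined paths have length at most $C\ell^2$, and the Cauchy--Schwarz inequality along them concludes.
\end{proof}

\section{Consequences of the spectral gap}\label{sec:conseq}

The gap gives the convergence of laws. We now upgrade it to the merging of trajectories driven by the same marks.

\begin{prop}\label{prop:Delta}
There exists a constant $t_0$ such that, for $\beta$ large enough and all $t\geqslant t_0$, $\Delta(t)\leqslant\exp(-(\ln t)^{1+3\kappa})$.
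\end{prop}

\begin{proof}
By stationarity and \eqref{eq:Peierls}, $\Delta(t)\leqslant4e^{-\beta/2}$, which settles $t\in[t_0,t_0^2]$ for large $\beta$. Let $t>t_0^2$ and assume the bound at $\sqrt t$. The estimates below hold for $t_0$ large, independently of $\beta$.

We work on the torus of side $L=\lceil30t\rceil$. Let $\psi(\zeta)=\PP(\Phi_{\sqrt t}\zeta\neq\Phi_{\sqrt t}\eta')$, where $\eta'$ has law $\mu$. By Lemmas~\ref{lem:cone} and~\ref{lem:gas}(3),
\[
\mu(\psi)\leqslant CL^d\big(\Delta(\sqrt t)+e^{-\sqrt t/3}\big)\leqslant1/8.
\]
Two processes started from $\zeta$ and $\zeta'$ differ at time $\sqrt t$ with probability at most $\psi(\zeta)+\psi(\zeta')$.

Write $y=\ln t$. Take $\ell=\lceil y^{1-\kappa}\rceil$ if $\beta\geqslant y^{5\kappa}$, and $\ell=\lceil y^{1+4\kappa}\rceil$ otherwise. In both cases $\beta\ell\geqslant y^{1+4\kappa}$, and Theorem~\ref{thm:gap} gives $\ln T\leqslant Cy^{1-\kappa}$, so that $T\leqslant\sqrt t$.

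Let $X,X'$ be Glauber processes with the same marks, started from independent samples of $\mu$. Set $M=\lceil y^2\rceil$, $s=t/M$ and $\varepsilon=\exp(-2y^{1+3\kappa})$. The events $A_j=\{X_{js}\neq X'_{js}\}$ decrease with $j$. Suppose that $\PP(A_M)>\varepsilon$.

Let $Z$ be the modified process with $Z_0=X_0$ and the same marks. Fix $j<M$ and condition on $A_j$. Then $Z_{js}$ has density at most $1/\varepsilon$ with respect to $\mu$. So at time $(j+1)s-\sqrt t$ the law of $Z$ is within $\varepsilon^{-1/2}e^{-(s-\sqrt t)/T}\leqslant1/16$ of $\mu$. Moreover $X=Z$ up to time $t$, except with conditional probability $CtL^{2d}e^{-\beta\ell/2}/\varepsilon\leqslant1/16$. Hence
\[
\E\big[\psi(X_{(j+1)s-\sqrt t})\,\big|\,A_j\big]\leqslant1/4,
\]
and the same holds for $X'$. This gives $\PP(A_{j+1}|A_j)\leqslant1/2$, so $\PP(A_M)\leqslant2^{-M}\leqslant\varepsilon$, a contradiction.

Thus $\PP(X_t\neq X'_t)\leqslant\varepsilon$. Going back to $\Z^d$ with the same two lemmas, $\Delta(t)\leqslant\varepsilon+e^{-\sqrt t/3}$, which completes the induction.
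\end{proof}

\section{Comparison with equilibrium}\label{sec:Harnack}

The following estimate has the form of Wang's Harnack inequality \cite{W}. What matters is that its constant does not depend on the volume in which contours are erased.

\begin{prop}\label{prop:Harnack}
There exists $C$ such that the following holds for every large enough $t_1=2^{j_1}$, and $\beta$ large enough in terms of $t_1$. Let $t\geqslant t_1$, and assume that $\delta(s)\leqslant\exp(-(\ln s)^{1+2\kappa})$ for all $s\in[t_1,t]$. Let $\cA$ contain all contours except a finite set $\mathcal N$ of contours rooted in some box $B(x,3t)$. Then, for $\eta$ of law $\pi$ and all measurable $f$ with values in $[0,1]$,
\[
\E f(\Phi_t\eta^{\cA})\leqslant C\,\pi(f)^{1/3}.
\]
\end{prop}

The proof requires a bound on the total weight of the contours whose addition is still felt at time $t$.

\begin{lem}\label{lem:pivotal}
In the setting of Proposition~\ref{prop:Harnack}, for every deterministic set $\mathcal B$ of contours, $\E e^{U}\leqslant C$, where
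\[
U=\sum_{\gamma\in\mathcal N}w(\gamma)\,\1\big\{\gamma\sim\eta,\ \Phi_t(\eta^{\mathcal B}+\gamma)\neq\Phi_t\eta^{\mathcal B}\big\}.
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:Harnack}]
By approximation, assume that $f$ is bounded away from zero. For $\lambda\in[0,1]$, form $\mathcal B$ by adding to $\cA$ each contour of $\mathcal N$ independently with probability $\lambda$. Set $G=f(\Phi_t\eta^{\mathcal B})$ and $p(\lambda)=\E G$. This is a polynomial, with $p(1)=\pi(f)$ by invariance. Differentiating and using \eqref{eq:Mecke},
\[
-p'(\lambda)=\sum_{\gamma\in\mathcal N}w(\gamma)\,\E\Big[\1_{\gamma\sim\eta}\big(G-f(\Phi_t(\eta^{\mathcal B}+\gamma))\big)\Big]\leqslant\E[GU].
\]
By Jensen's inequality under the measure $G\,d\PP/p$, and Lemma~\ref{lem:pivotal} applied conditionally on $\mathcal B$,
\[
\frac{\E[GU]}{p}\leqslant\ln\frac{\E[Ge^U]}{p}\leqslant C+\ln\frac1p.
\]
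So $v=C+\ln(1/p)$ satisfies $v'\leqslant v$. Hence $v(0)\geqslant v(1)/3$, which is the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pivotal}]
Let $2^J\leqslant t<2^{J+1}$. For $j_1\leqslant j\leqslant J$ and $r=2^j$, say that $\gamma$ is \emph{visible} at level $j$ if $w(\gamma)\geqslant r^{-4d}$. A dyadic cube of side $r$ is \emph{active} if it contains the root of a contour that is visible at level $j$ and contributes to $U$. Below level $J$, the parent of an active cube is active.

\emph{Reduction to active cubes.} The sum of $w(\gamma)^{1/2}$ over the contours with a given root is at most one. For $j>j_1$, the contours that first become visible at level $j$ and are rooted in a given cube of this level thus have total weight at most $2^{dj}2^{-2d(j-1)}\leqslant1$. At level $j_1$ the corresponding weight is at most $Ct_1^de^{-\beta}\leqslant1$. The contours of $\mathcal N$ that are never visible weigh at most $(7t)^d2^{-2dJ}\leqslant1$ in total. Hence $U\leqslant1+n_*$, where $n_*$ is the number of active cubes at all levels.

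\emph{One cube.} Consider a cube of side $r=2^j$ with a corner at $y$. Call it \emph{bad} if the event $\mathcal L(y,r)$ of Lemma~\ref{lem:cone} fails, or if $\Phi_r(\eta^{\mathcal B}+\gamma)\neq\Phi_r\eta^{\mathcal B}$ for some $\gamma\sim\eta$ rooted in the cube and visible at level $j$. Since merged trajectories stay together, active cubes are bad.

There are at most $r^{5d}$ visible contours rooted in the cube, and they lie in $B(y,2r)$. On $\mathcal L(y,r)$, a discrepancy at time $r$ can only occur in $B(y,3r)$. So badness depends only on the clocks and marks in $B(y,11r)$ and on the contours of $\eta$ meeting $B(y,4r)$. By \eqref{eq:Mecke}, for given $\gamma$ and $u$,
\begin{align*}
\PP\big(\gamma\sim\eta,\ \Phi_r(\eta^{\mathcal B}+\gamma)(u)\neq\Phi_r\eta^{\mathcal B}(u)\big)&\leqslant\frac{\PP\big(\Phi_r\eta^{\mathcal B\cup\gamma}(u)\neq\Phi_r\eta^{\mathcal B\setminus\gamma}(u)\big)}{w(\gamma)}\\&\leqslant2r^{4d}\delta(r).
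\end{align*}
The cube is therefore bad with probability at most $e^{-r/2}+Cr^{10d}\delta(r)$.

\emph{Several cubes.} Among $n$ cubes of level $j$, at least $n/C$ are at mutual distances larger than $30r$. By Lemma~\ref{lem:decouple} and the assumption on $\delta$, for $j_1$ large the $n$ cubes are all bad with probability at most $\exp(-nj^{1+2\kappa}/C)$.

Now consider a family of $n$ cubes, $n_j$ of which are at level $j$, and set $\Sigma=\sum_{j\geqslant j_1}j^{-1-2\kappa}$. Some level satisfies $n_jj^{1+2\kappa}\geqslant n/\Sigma$. So all cubes of the family are bad with probability at most $e^{-n/(C\Sigma)}$. The active cubes form a subforest of the dyadic trees, rooted among the boundedly many cubes of level $J$ that meet $B(x,3t)$. There are at most $C^{n+1}$ such forests of size $n$. Thus
\[
\E e^{n_*}\leqslant\sum_{n\geqslant0}C^{n+1}e^ne^{-n/(C\Sigma)}\leqslant C,
\]
provided $j_1$ is large enough for $\Sigma$ to be small.
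\end{proof}

\section{Perspectives}

The convergence of the series $\Sigma$ is where the sublinear exponent of Theorem~\ref{thm:gap} is needed. The easy bound $T\leqslant e^{C\ell}$ only leads to polynomial decay, and then to a harmonic series. In the other direction, a bound on $T$ polynomial in $\ell$ should give polylogarithmic relaxation times. Our loss comes from translating part of a droplet rigidly, and avoiding it would require a finer description of the motion of interfaces.

Besides the condition $k\leqslant d-2$, Assumption~\ref{assu} enters only through Lemma~\ref{lem:notrap}. It would be interesting to allow finite local minima of the energy, or phases that are not related by a symmetry, and so to cover general Pirogov--Sinai models. For the Potts model with $q\geqslant3$, the temperatures between our range and the critical one remain open.

\appendix

\section{Local moves and speed of propagation}

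\begin{lem}\label{lem:notrap}
For every contour $\gamma$ of $\Z^d$ of size $n$, there is a sequence $\gamma=\gamma_0,\dots,\gamma_M=0$ with $M\leqslant Cn^d$, $|\gamma_j|\leqslant n$ and $\gamma_{j+1}=\gamma_j+a_j\nabla\1_{c_j}$, where the sites $c_j$ are within distance $Cn$ of $\gamma$.
\end{lem}

\begin{proof}
If $k=0$, then $\gamma=\nabla\sigma$ with $\sigma$ vanishing outside a box of side $Cn$, because the complement of a box is connected. Set the spins of this box to zero in lexicographic order. At each stage, on each line parallel to an axis, $\sigma$ has been replaced by zero on a half-line. As $\sigma$ vanishes at infinity, this does not increase the number of colour changes along the line.

If $q=2$ and $k=d-2$, then $\gamma$ is an even subgraph of the dual lattice, and $\nabla\1_c$ is the boundary of a dual plaquette. Decompose $\gamma$ into edge-disjoint closed walks. Exchanging two consecutive steps along different axes adds the boundary of a plaquette, and cancelling two consecutive opposite steps changes nothing modulo $2$. At most $n^2$ exchanges sort the steps of each walk by axis, after which they all cancel. The total length never increases.
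\end{proof}

\begin{lem}\label{lem:cone}
Let the clock rate be a small enough constant, and $r$ be larger than a constant. There is an event $\mathcal L(x,r)$ of probability at least $1-e^{-r/2}$, determined by the clocks in $B(x,11r)$, on which the following holds for $t\leqslant r$ and $r'\leqslant9r$. The restriction of $\Phi_t\eta$ to $B(x,r')$ depends only on $\eta$ in $B(x,r'+r)$ and on the clocks and marks in $B(x,11r)$. Two processes (of spins or of syndromes) that initially agree outside $B(x,r')$ agree outside $B(x,r'+r)$ at time $t$.
\end{lem}

\begin{proof}
An update reads and changes only checks within distance one. So information travels along chains of rings at increasing times, with successive sites at distance at most two. Let $\mathcal L(x,r)$ be the event that no chain of $n=\lfloor r/4\rfloor$ rings in $[0,r]$ starts in $B(x,10r)$. With clock rate $\lambda_0$, it fails with probability at most $Cr^d(C\lambda_0r)^n/n!\leqslant e^{-r/2}$.
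\end{proof}

\section{Contour gases}

Throughout, $\beta$ is larger than a constant.

\begin{lem}\label{lem:gas}
\begin{enumerate}
\item For any gas and any finite set $S$ of checks,
\begin{equation}\label{eq:Peierls}
\PP(S\subset\mathrm{supp}\,\eta)\leqslant(2e^{-\beta/2})^{|S|}.
\end{equation}
\item Let $r,r'\geqslant1$. If two gases allow all contours of size at most $r$ contained in $B(x,r'+2r)$, then the two laws of the family of contours meeting $B(x,r')$ are within $Cr'^de^{-r}$ in total variation. Consequently $\pi$ exists. It satisfies \eqref{eq:Peierls}, is invariant for the dynamics, and for bounded $G$,
\begin{equation}\label{eq:Mecke}
\E_\pi\big[\1_{\gamma\in\eta}G(\eta-\gamma)\big]=w(\gamma)\,\E_\pi\big[\1_{\gamma\sim\eta}G(\eta)\big].
\end{equation}
\item On a large torus, for $r\leqslant\sqrt L$, the $\mu$-probability that some contour is larger than $r$ is at most $CL^de^{-\beta r/2}$. Conditionally on the contrary, $\mu$ is the gas of contours of size at most $r$. Under $\mu$, or under $\mu$ so conditioned with $r=\sqrt L$, the law of the contours meeting a box of radius at most $L/4$ is within $e^{-\sqrt L/2}$ of their law under $\pi$.
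\end{enumerate}
\end{lem}

\begin{proof}
Given contours are all present with probability at most the product of their weights. Summing over the families that cover $S$ gives the bound $e^{-\beta|S|/2}\prod_{u\in S}(1+\sum_{\gamma\ni u}w(\gamma)^{1/2})$, hence \eqref{eq:Peierls}.

For the second point we follow \cite{vdB}. Take independent samples of the two gases, and consider the components of the union of their supports that meet $B(x,r')$. By \eqref{eq:Peierls}, they all have size at most $r$, except with probability $Cr'^de^{-r}$. On this event, exchanging the two samples on these components is a measure-preserving involution, which proves the bound. The gas of contours in $B(0,n)$ is the measure proportional to $e^{-\beta|\eta|}$ on the closed cochains supported there. It satisfies \eqref{eq:Mecke} for $\gamma$ in this box, and is reversible for the updates away from its boundary. These properties pass to the limit.

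On the torus, contours of size at most $\sqrt L$ are coboundaries by Lemma~\ref{lem:notrap}. This identifies the conditional law. It also shows that erasing all contours larger than $r$ from a syndrome leaves a syndrome. So such contours exist with probability at most $\prod_{|\gamma|>r}(1+w(\gamma))-1$, which gives the stated bound. The last claim then follows from the second point with $r=\sqrt L$.
\end{proof}

\begin{lem}\label{lem:decouple}
Let $\eta$ have law $\pi$, let $r$ be larger than a constant, and let $x_1,\dots,x_n$ be at mutual distances larger than $30r$. Suppose that each event $A_i$ has probability at most $p$, and depends only on the contours meeting $B(x_i,4r)$ and on the clocks and marks in $B(x_i,11r)$. Then $\PP(\bigcap_iA_i)\leqslant(p+e^{-r/2})^n$.
\end{lem}

\begin{proof}
Let $I$ be the set of $i$ such that a contour larger than $r$ meets $B(x_i,10r)$. By \eqref{eq:Peierls}, $\PP(I=I_0)\leqslant(Cr^de^{-r})^{|I_0|}$ for each $I_0$. Fix $i$. Condition on the clocks and marks outside $B(x_i,11r)$, and on all contours except those of size at most $r$ rooted in $B(x_i,8r)$. This determines $I$ and the other events $A_j$. If $i\notin I$, the remaining contours form a gas that allows every contour of size at most $r$ in $B(x_i,6r)$. By Lemma~\ref{lem:gas}(2), $A_i$ then has conditional probability at most $p+Cr^de^{-r}$. We apply this successively to all $i\notin I_0$ and sum over $I_0$.
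\end{proof}

\begin{lem}\label{lem:birth}
Let $\Omega$ be a finite set of compatible families of contours, stable under removal of contours, and let $\nu\propto\prod w(\gamma)$ on $\Omega$. Given $\eta+\gamma\in\Omega$, say that $\gamma$ blocks $\gamma'\neq\gamma$ if $\gamma'$ can be added to $\eta$ but not to $\eta+\gamma$ within $\Omega$. If the sum of $w(\gamma')|\gamma'|$ over the blocked contours is always at most $|\gamma|/2$, then
\[
\Var_\nu f\leqslant2\sum_\eta\nu(\eta)\sum_{\gamma\in\eta}\big(f(\eta)-f(\eta-\gamma)\big)^2.
\]
This applies in particular to every gas.
\end{lem}

\begin{proof}
The sum is the Dirichlet form of the process of \cite{FFG} (see also \cite{CGGPSV}), in which each contour dies at rate one and $\gamma$ is born, if allowed, at rate $w(\gamma)$. Define the distance between two families as the total size of the contours in their symmetric difference. For two copies that differ by $\gamma$ and use the same births and deaths, this distance has drift at most $-|\gamma|/2$. By path coupling the process contracts the associated Wasserstein distance at rate $1/2$. Such a rate bounds the spectral gap from below \cite[Theorem 13.1]{LP}.
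\end{proof}

\end{document}
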